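# Crossings in random connection models without sprinkling, symmetry or finite range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a stationary marked random connection model in dimension $d\ge2$ with bounded expected degrees. We prove that if it percolates at intensity $\lambda$, then at $\lambda$, and even slightly below, an infinite cluster contains order $\ell^{d-1}$ disjoint crossings of a box of size $\ell$, with failure probability at most $e^{-c\ell^{d-1}}$. This removes the finite range, symmetry and uniqueness hypotheses from a theorem of Faggionato and Hartarsky, as well as the increase of intensity that it requires. It follows that there is no infinite cluster at criticality, in these models and in irreducible summable long-range percolation on $\mathbb Z^d$. An example shows that bounded expected degrees cannot be replaced by finiteness of all moments.

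## 1. Introduction

Let $d\ge 2$, let $\nu$ be a probability measure on a Polish space $\mathbb M$, and put $\mu=\mathrm{Leb}\otimes\nu$ on $\mathbb X=\mathbb R^d\times\mathbb M$. Let $\varphi:\mathbb X^2\to[0,1]$ be measurable with $\varphi(s,t)=\varphi(t,s)$. The vertices of the random connection model $G_\rho$ form a Poisson process of intensity $\rho\mu$. Each pair $s,t$ is joined independently with probability $\varphi(s,t)$. We call $\varphi$ *stationary* if it is invariant under translations of $\mathbb R^d$.

Locations and lengths refer to the $\mathbb R^d$ coordinate and the sup norm. Write $\Lambda_r(x)=x+[-r,r]^d$ and $\Lambda_r=\Lambda_r(0)$. Let $G[W]$ be the subgraph induced by the vertices in $W\subset\mathbb R^d$, and let $G^R_\rho$ be $G_\rho$ without its edges longer than $R$.

A *crossing* of $\Lambda_\ell$ is a self-avoiding path in $\mathbb R\times[-\ell,\ell]^{d-1}$ with at least three vertices. Its first vertex lies to the left of $\Lambda_\ell$, its last vertex lies to the right, and the others lie in $\Lambda_\ell$.

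### Previous results

Faggionato and Hartarsky [FH, Theorem 2.4], extending [Ta, FM], assume that:

1. $\varphi$ is stationary;
2. $\varphi$ has finite range;
3. $\varphi$ is invariant under coordinate permutations and reflections;
4. $G_\rho$ has at most one infinite cluster for all $\rho\ge\lambda$;
5. $G_\lambda$ has an infinite cluster.

For $\rho>\lambda$ they prove that the infinite cluster contains $c\ell^{d-1}$ vertex-disjoint crossings with probability at least $1-e^{-c\ell^{d-1}}$, and that a thick slab percolates. Penrose [Pen] independently proved slab percolation for unmarked, radially nonincreasing $\varphi$ of finite range. Boolean models of balls with unbounded radii are treated in [DT, FH].

The case $\rho=\lambda$ is tied to the absence of percolation at criticality. On $\mathbb Z^d$ this was settled in 2026 through an inequality conjectured by Kozma and Nitzan [KN]; see [Le, OA, BR, Go2].

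For long-range percolation with kernel $J$, Pei [Pei], extending [ARPS], proved absence of critical percolation when $J$ has the lattice symmetries, $J(e_1)>0$ and $\liminf_n n^d\sum_{|x|>n}J(x)=0$. Berger [Be] treated $J(x)\gtrsim|x|^{-s}$ with $s<2d$. Neither result covers $J(x)\asymp|x|^{-2d}$. That long edges can be removed from a supercritical model is known under symmetry and decay assumptions [Bä], and for non-summable kernels [HST].

### New results

Besides stationarity we assume only
$$\Delta:=\sup_{s\in\mathbb X}\int\varphi(s,t)\,\mu(dt)<\infty. \tag{B}$$
This holds for every $\varphi$ of finite range and every integrable unmarked $\varphi$. Let $\mathcal N^R_\ell$ be the maximal number of vertex-disjoint crossings of $\Lambda_\ell$ contained in a single infinite cluster of $G^R_\rho$.

**Theorem 1.** *Let $d\ge2$ and let $\varphi$ be stationary and satisfy (B). Suppose that $G_\lambda$ has an infinite cluster with positive probability. Then there are $\lambda'<\lambda$ and $c,R,\ell_0\in(0,\infty)$ such that, for all $\rho\ge\lambda'$ and $\ell\ge\ell_0$,*
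$$\mathbb P_\rho\big(\mathcal N^R_\ell\ge c\ell^{d-1}\big)\ge1-e^{-c\ell^{d-1}}.$$
*For these $\rho$, the graph $G^R_\rho$ almost surely has an infinite path in $\mathbb R^2\times[-R,R]^{d-2}$.*

Thus hypotheses 2–4 of [FH] are unnecessary, and $\rho=\lambda$ is allowed. By [FH, Lemma 2.9], the conductivity $\sigma_\ell$ across $\Lambda_\ell$ then satisfies $\liminf\ell^{2-d}\sigma_\ell>0$ almost surely whenever there is an infinite cluster.

**Corollary 2.** *Let $d\ge2$.*

*(a) If $\varphi$ is stationary and satisfies (B), there is no infinite cluster at the critical intensity $\lambda_c$. The critical intensity of $G^R$ restricted to $\mathbb R^2\times[-R,R]^{d-2}$ tends to $\lambda_c$ as $R\to\infty$.*

*(b) Let $J:\mathbb Z^d\setminus\{0\}\to[0,\infty)$ be even and summable, with support generating $\mathbb Z^d$. Open each edge $\{x,y\}$ independently with probability $1-e^{-\beta J(x-y)}$. There is no infinite cluster at $\beta_c(J)$, and $\beta_c(J\mathbf 1_{|\cdot|\le r})\to\beta_c(J)$ as $r\to\infty$.*

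Some hypothesis of the type (B) is needed.

**Theorem 3.** *For every $d\ge2$ there is a stationary model with the symmetries of hypothesis 3 such that:*

- *the expected degree $\int\varphi((0,m),t)\,\mu(dt)$ has all moments under $\nu$;*
- *$G_\rho$ has exactly one infinite cluster for every $\rho>0$;*
- *for small $\rho$ and all $\ell\ge4$, with probability at least $1/2$ the box $\Lambda_\ell$ has no crossing.*

We deduce Theorem 1 and Corollary 2 from the following statement.

**Theorem 4.** *The conclusions of Theorem 1 hold if $\varphi$ satisfies (B), is invariant under translations by $\mathbb Z^d$, and $G_\lambda$ almost surely has exactly one infinite cluster.*

### Method

The proof uses neither the Kozma–Nitzan inequality nor dynamic renormalisation. Its main ingredient is Lemma 5: if every bipartition of $k$ terminals can be disconnected with probability $e^{-O(k)}$, then some terminal is isolated with probability bounded below.

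This implies that a colouring of the clusters can be guessed at small cost (Section 4). A binary search with these guesses pins any macroscopic interface to deterministic locations, where it is very unlikely (Section 5). An induction on scales then gives a finite-size criterion (Section 6).

Several tools are borrowed. Coupling a conditioned measure to the product measure along an exploration is in the spirit of Vanneuville [Va], and entropy along explorations is used by Dewan and Muirhead [DM]. The sampling argument in Section 4 adapts one of Dudley [Du]. Binary search with backtracking is from [FRPU]. The final count of crossings is classical, as in [FH].

## 2. An inequality on finite graphs

Let $H$ be a finite graph with vertex set $V\sqcup T$, where $|T|=k\ge2$. The *terminals* $T$ are always open and pairwise non-adjacent. The *sites* $V$ are open independently with probability $p\in(0,1/2]$. Call the configuration $\omega$ and its law $P$. Assume that each site has at most $D/p$ neighbours in $V$ and at most one in $T$.

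For $B\subset T$, let $E_B$ be the event that no open path joins $B$ to $T\setminus B$.

**Lemma 5.** *For all $D,K>0$ there is $\kappa(D,K)>0$ such that, if $P(E_B)\ge e^{-Kk}$ for all $B\subset T$, then $P(E_{\{i\}})\ge\kappa(D,K)$ for some $i\in T$.*

**Proof.** For a set $C$ of open vertices, let $\partial C$ be the set of edges with both endpoints open and exactly one endpoint in $C$.

**Step 1: a random cut with few edges.** Fix $B$ and put $A=T\setminus B$ and $P^B=P(\cdot\mid E_B)$. Explore from $A$ by repeatedly querying the first unqueried site, in a fixed order, that is adjacent to $A$ or to a site found open. The outcome determines whether $E_B$ occurs.

Suppose $z$ is queried after a history $h$. Put
$$u_a=P(E_B\mid h,\omega_z=a),\qquad u=(1-p)u_0+pu_1 .$$
Since $u_1\le u_0$, we have $q_z:=P^B(\omega_z=1\mid h)=pu_1/u\le p$. Moreover,
$$P^B(z\text{ is closed and opening it destroys }E_B\mid h)=\frac{(1-p)(u_0-u_1)}{u}=1-\frac{q_z}p. \tag{1}$$

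Now sample $\omega\sim P$ and run the following modified exploration. A queried open site is *accepted* with probability $q_z/p$, using an independent coin. Every other queried site is *rejected* and treated as closed. Let $O$ and $N$ be the sets of accepted and rejected sites, and call $\tau=(B,O,N)$ the *transcript*. Its probability given $\omega$ and $B$ is
$$\prod_{z\in O}\frac{q_z}p\,\omega_z\ \prod_{z\in N}\Big(1-\frac{q_z}p\,\omega_z\Big). \tag{2}$$

Each queried site is accepted with conditional probability $q_z$. Given $\tau$, the sites are independent. They are open with probability $1$ on $O$, probability $\beta_z=(p-q_z)/(1-q_z)$ on $N$, and probability $p$ elsewhere. Hence the configuration $\omega'$ obtained from $\omega$ by closing $N$ has law $P^B$.

Let $F=(V\cup B)\setminus(O\cup N)$ be the *free region*. Since $\omega'\in E_B$,
$$\text{no vertex of }F\text{ is adjacent to }A\cup O. \tag{3}$$
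Let $C$ be the set of vertices joined to $B$ by open paths in $F$. Then $C\cap T=B$, and every open neighbour of $C$ outside $C$ lies in $N$. Given $\tau$, the set $C$ is independent of $\omega|_N$. Writing $\deg_C(z)$ for the number of neighbours of $z$ in $C$, we get
$$E|\partial C|=E\sum_{z\in N}\beta_z\deg_C(z).$$

Write $z\sim C$ if $\deg_C(z)\ge1$. In that case take a shortest path in $C$ from $B$ to a neighbour of $z$. It contains exactly one neighbour of $z$. Any other neighbour $v\in C$ is an open site of $F$, and $z\sim C$ still holds after closing $v$. Given $\tau$, this has probability at most $pP(z\sim C\mid\tau)$ for each $v$. Therefore
$$E[\deg_C(z)\mid\tau]\le(1+D)\,P(z\sim C\mid\tau).$$

If $z\in N$ and $z\sim C$, then opening $z$ in $\omega'$ destroys $E_B$. By (1),
$$E|\partial C|\le(1+D)\,E\sum_{z\text{ queried}}\frac{(p-q_z)^2}{p(1-q_z)}\le4(1+D)\,E\sum_{z\text{ queried}}\mathrm{kl}(q_z\|p).$$
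Here $\mathrm{kl}$ is the Bernoulli relative entropy, and we used $\mathrm{kl}(q\|p)\ge(p-q)^2/(2p)$ for $q\le p$. By the chain rule, the last expectation is the relative entropy of the exploration under $P^B$ with respect to $P$. This equals $\log(1/P(E_B))$. Thus
$$E|\partial C|\le K_1k,\qquad K_1:=4(1+D)K. \tag{4}$$

**Step 2: combining several cuts.** From now on $B$ is uniform and independent of $\omega$. Let $\mathbf P$ be the law of $\tau$ given $\omega$. For open vertices $v$ and edges $e$ with open endpoints, set
$$a(v)=\mathbf P(v\notin C),\qquad a_i(v)=\mathbf P(v\notin C,\ i\in B),\qquad r(e)=\mathbf P(e\in\partial C).$$
Across $e$, the functions $a$ and $a_i$ change by at most $r(e)$. By (4), $E\sum_er(e)\le K_1k$.

If $a(v)>0$, then
$$\#\{i: a_i(v)\le a(v)/4\}\le8\log(1/a(v)). \tag{5}$$
Indeed, the law of $B$ under $\mathbf P(\cdot\mid v\notin C)$ has relative entropy at most $\log(1/a(v))$ with respect to the uniform law. This entropy is at least the sum of the relative entropies of the $k$ marginals. By Pinsker's inequality, each $i$ counted in (5) contributes at least $1/8$.

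Let $\alpha_0\in(0,1/e)$ and $j\in\mathbb N$ be constants to be chosen. For $\alpha\in[\alpha_0,1/e]$ and $\theta\in[\alpha_0/8,\alpha_0/4]$, put
$$U_i(\alpha,\theta)=\{v:a(v)\ge\alpha,\ a_i(v)\le\theta\}\ \subset\ \bar U_i:=U_i(\alpha_0,\alpha_0/4).$$
These sets contain $i$ and no other terminal, because $a(i)=1/2$, $a_i(i)=0$, and $a_i(i')=1/4$ for $i'\ne i$. By (5), a vertex lies in at most $8\log(1/\alpha)$ of the sets $U_i(\alpha,\theta)$. In particular it lies in at most $w:=8\log(1/\alpha_0)$ of the sets $\bar U_i$.

For $i\in T$, define a law $P_i$ as follows. Sample $\omega\sim P$. Given $\omega$, independently sample $\tau_0$ from $\mathbf P(\cdot\mid i\notin B)$ and $\tau_1,\dots,\tau_j$ from $\mathbf P(\cdot\mid i\in B)$. Objects associated with $\tau_t$ carry the index $t$. Let $Z_i$ be the connected component of $i$ in $(C_1\cap\dots\cap C_j)\setminus C_0$. Then
$$P_i(v\in Z_i\mid\omega)\le\min\{2a(v),\,(1-2a_i(v))^j\}. \tag{6}$$

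If $Z_i\not\subset\bar U_i$, then for every $(\alpha,\theta)$ there is an edge $e=uv$ with $u\in U_i(\alpha,\theta)$ and $v\in Z_i$ such that
$$\text{(I)}\quad a(v)<\alpha\le a(u)\qquad\text{or}\qquad\text{(II)}\quad a_i(u)\le\theta<a_i(v).$$
Take a union bound over edges and sum over $i$. Then average over uniform $\theta$ and over an independent $\alpha$ with density
$$\frac1{\alpha\,\log(1/\alpha)\,\log\log(1/\alpha_0)}\quad\text{on }[\alpha_0,1/e].$$

For fixed $\alpha$, an edge satisfying (I) contributes at most $8\log(1/\alpha)\cdot2\alpha$, by (5) and (6). Its averaged contribution is therefore at most $16\,r(e)/\log\log(1/\alpha_0)$.

For (II), each of the two orientations of $e$ involves at most $w$ indices $i$. For each of them, $\theta$ falls in the required interval with probability at most $8r(e)/\alpha_0$, and then (6) is at most $(1-\alpha_0/4)^j$. Hence
$$\sum_iP_i(Z_i\not\subset\bar U_i)\le K_1k\left(\frac{16}{\log\log(1/\alpha_0)}+\frac{16w}{\alpha_0}\Big(1-\frac{\alpha_0}4\Big)^j\right).$$
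Choose $\alpha_0$ and then $j$, depending only on $K_1$, so that this is at most $k/4$.

We have $\partial Z_i\subset\bigcup_{t=0}^j\partial C_t$ and $P_i(e\in\partial C_t\mid\omega)\le2r(e)$. An edge meets at most $2w$ of the sets $\bar U_i$, so
$$\sum_iE_i\big[|\partial Z_i|;\,Z_i\subset\bar U_i\big]\le4w(j+1)K_1k.$$
Put $n=16w(j+1)K_1$. By Markov's inequality there is a terminal $i$, fixed from now on, with
$$P_i\big(Z_i\cap T=\{i\},\ |\partial Z_i|\le n\big)\ge1/2. \tag{7}$$

**Step 3: closing the cut.** We use two facts.

First, by (2) and Bayes' formula, the law of $\omega$ given any subfamily of the transcripts is a product measure. A site accepted in none of these transcripts is open with probability at most $p\le1/2$.

Second, suppose that, given a $\sigma$-field $\mathcal F$, the variable $S$ is a sum of independent Bernoulli variables with parameters at most $1/2$. Then for $\mathcal A\in\mathcal F$,
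$$P_i(\mathcal A,\ S=0)\ge\big(2^{-n}P_i(\mathcal A,\ S\le n)\big)^4. \tag{8}$$
Indeed, $1-\beta\ge(1-\beta/2)^4$ on $[0,1/2]$. So $P_i(S=0\mid\mathcal F)\ge E_i[2^{-S}\mid\mathcal F]^4$, and Jensen's inequality gives (8).

Put $F^*=F_1\cap\dots\cap F_j$ and $N^*=\{z\in N_0\cap F^*:z\sim C_0\}$. Let $Y$ be the open cluster of $i$ in $F^*$, and $Y'$ its open cluster in $F^*\setminus N^*$. Then $Y\subset C_1\cap\dots\cap C_j$. An open path in $F^*$ from $i$ can enter $C_0$ only from $N^*$, so $Y'\subset Z_i$.

Let $S_0$ count the open sites of $N^*$ adjacent to $Y'$. Each of them lies in $Z_i$ and has a neighbour in $C_0$, so $S_0\le|\partial Z_i|$. Let $S_1$ count the open vertices outside $F^*$ adjacent to $Y'$. None of them lies in $Z_i$, so $S_1\le|\partial Z_i|$.

Condition on $\tau_0,\dots,\tau_j$ and on $\omega$ outside $N_0$. This determines $C_0$ and $N^*$. Condition further on $\omega$ on $N_0\setminus N^*$. Now $Y'$ and $S_1$ are determined, and the sites of $N^*$ are independent with parameters at most $1/2$. By (7) and (8),
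$$P_i\big(Y'\cap T=\{i\},\ S_1\le n,\ S_0=0\big)\ge2^{-4(n+1)}.$$
On this event $Y=Y'$.

Next condition only on $\tau_1,\dots,\tau_j$ and on $\omega$ in $F^*$. This determines $Y$. By (3), the neighbours of $Y$ outside $F^*$ are sites accepted in none of $\tau_1,\dots,\tau_j$. Apply (8) to the number of these that are open. With probability at least
$$\kappa:=\big(2^{-n}\,2^{-4(n+1)}\big)^4,$$
none of them is open and $Y\cap T=\{i\}$. Then $Y$ is the whole open cluster of $i$, so $E_{\{i\}}$ occurs. Since $\omega$ has law $P$ under $P_i$, the lemma follows. ∎

**Lemma 6.** *Assume (B). Let $W\subset\mathbb R^d$ be a bounded Borel set, and let $(W_i)_{i\in T}$ be $k\ge2$ disjoint Borel subsets. Let $E_B$ be the event that no path of $G_\lambda[W]$ joins $\bigcup_{i\in B}W_i$ to $\bigcup_{i\notin B}W_i$. If $\mathbb P(E_B)>e^{-Kk}$ for all $B$, then $\mathbb P(E_{\{i\}})\ge\kappa(\lambda\Delta+1,K)$ for some $i$.*

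**Proof.** Site percolation with parameter $p$ on $H_p=G_{\lambda/p}[W]$ gives $G_\lambda[W]$. Let $p\to0$. By the Mecke formula and a Poisson tail bound, the maximal degree of $H_p$ is at most $(\lambda\Delta+1)/p$ with probability tending to one.

Consider two conditionally independent percolations on $H_p$. Except with probability at most $p\lambda|W|$, no vertex is open in both. The vertices open only in the first, and those open only in the second, induce independent copies of $G_{\lambda(1-p)}[W]$. Hence $\mathbb E[\mathbb P(E_B\mid H_p)^2]\to\mathbb P(E_B)^2$, and so $\mathbb P(E_B\mid H_p)\to\mathbb P(E_B)$ in probability.

For each $i$, add a terminal adjacent to all vertices of $H_p$ in $W_i$. Apply Lemma 5 conditionally on $H_p$ and pass to the limit. ∎

## 3. Local representatives

In Sections 3–6 we assume the hypotheses of Theorem 4. Write $G=G_\lambda$, and let $\mathcal C_\infty$ be its infinite cluster. Let $h$ be the binary entropy function, with natural logarithms. Fix
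$$\zeta=2^{-d-2},\qquad\xi=\frac\zeta{2d},\qquad\eta=\frac\xi{24}.$$
Fix $\gamma\in(0,\eta)$ with $h(12\gamma)+12\gamma\log2<\eta/4$, and put
$$\varepsilon_1=\tfrac12\,\kappa(\lambda\Delta+1,\,3/\gamma).$$
Finally, let $\varepsilon\in(0,\zeta\varepsilon_1/12]$ be small enough for Lemma 7 below. This requirement depends only on $\gamma$ and $\lambda\Delta$.

Take integers $b<b_1<b_2$. For $x\in\mathbb Z^d$, call a vertex in $\Lambda_b(x)$ *$x$-escaping* if its cluster in $G[\Lambda_{b_2}(x)]$ leaves $\Lambda_{b_1}(x)$. Let $v_x$ be the lexicographically first such vertex, if there is one. Call an edge *long* if its length exceeds $b_2-b_1$. The site $x$ is *good* if both of the following hold, and *bad* otherwise.

- **(G1)** The vertices $v_x,v_{x+e_1},\dots,v_{x+e_d}$ exist. They and all $x$-escaping vertices lie in one cluster of $G[\Lambda_{b_2}(x)]$.
- **(G2)** No long edge has an endpoint in $\Lambda_{b_1}(x)$.

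We choose $b,b_1,b_2$ so that each of the following is at most $\varepsilon$:

- the probability that (G1) fails;
- the probability that $v_x$ does not exist or is not in $\mathcal C_\infty$;
- the expected number of endpoints of long edges in $\Lambda_{b_1}(x)$, counted with multiplicity.

To do so, first take $b$ such that $\Lambda_b$ meets $\mathcal C_\infty$ with high probability. Then take $b_1$ such that, with high probability, all finite clusters meeting $\Lambda_b$ lie in $\Lambda_{b_1}$. Finally let $b_2\to\infty$. By uniqueness, the finitely many vertices of $\mathcal C_\infty$ in $\Lambda_{b+1}$ are eventually joined within $\Lambda_{b_2}$ to each other and to the complement of $\Lambda_{b_1}$. The third quantity tends to zero by dominated convergence.

Put $s=2b_2+3$. A set $X\subset\mathbb Z^d$ is *separated* if its points are at mutual distance at least $s$. A *window* for $X$ is a bounded Borel set $W\supset X+\Lambda_{b_2}$.

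Write $x\equiv_Wy$ if $x=y$, or if $v_x$ and $v_y$ exist and are connected in $G[W]$. This is an equivalence relation. When $W$ is a window for the sites involved, it has two properties.

- **(P1)** If $x$ is good, then $x\equiv_Wx+e_a$ for $1\le a\le d$.
- **(P2)** If $x,y$ are good, $|x-y|\ge s$, and a path of $G[W]$ joins $\Lambda_b(x)$ to $\Lambda_b(y)$, then $x\equiv_Wy$.

Property (P1) is part of (G1). For (P2), the first vertex of the path outside $\Lambda_{b_1}(x)$ lies in $\Lambda_{b_2}(x)$ by (G2). So the path starts at an $x$-escaping vertex, and likewise it ends at a $y$-escaping vertex.

**Lemma 7.** *If $X$ is separated and $|X|=k\ge1$, then $X$ contains at least $\gamma k$ bad sites with probability at most $e^{-2k}$.*

**Proof.** Condition (G1) depends only on $G[\Lambda_{b_2+1}(x)]$. By independence, it fails at $\gamma k/2$ or more sites with probability at most $2^k\varepsilon^{\gamma k/2}$. This is at most $e^{-3k}$ for small $\varepsilon$.

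Let $\Gamma$ be the graph formed by the long edges with an endpoint in $X+\Lambda_{b_1}$. It is almost surely finite, and its number $n$ of vertices bounds the number of failures of (G2). Let $g(t)$ be the expected $\Gamma$-degree of a point added at $t\in\mathbb X$. Then $g\le\lambda\Delta$ and $\lambda\int g\,d\mu\le2k\varepsilon$.

A finite graph without isolated vertices is spanned by vertex-disjoint stars, each having at least one edge. So for $z\ge1$, we can bound $z^n$ by the sum of $z^{\#\text{vertices}}$ over all families of vertex-disjoint stars in $\Gamma$. The multivariate Mecke formula gives
$$\mathbb Ez^n\le\exp\Big(\sum_{j\ge1}\frac{z^{j+1}}{j!}\,\lambda\!\int g^j\,d\mu\Big)\le\exp\big(2k\varepsilon z^2e^{z\lambda\Delta}\big).$$
Take $z=e^{8/\gamma}$. For small $\varepsilon$ the right side is at most $e^k$, so $\mathbb P(n\ge\gamma k/2)\le e^{-3k}$. Finally, $2e^{-3k}\le e^{-2k}$. ∎

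## 4. Guessing a colouring of the clusters

**Lemma 8.** *There is a constant $f_0$ with the following property. Let $X$ be separated with $|X|=k$. Let $W$ be a window for $X$ with $\mathbb P(x\not\equiv_Wy)\le\varepsilon_1$ for all $x,y\in X$. Let $\sigma:X\to\{0,1\}$ be a random colouring that is constant on the classes of $\equiv_W$.*

*If $E$ is an event with $\mathbb P(E)\ge e^{-f}$, where $f_0\le f\le k$, then there is a deterministic $g:X\to\{0,1\}$ such that*
$$\mathbb P\big(E,\ \#\{x:\sigma(x)\ne g(x)\}\le\eta k\big)\ge e^{-(1+\eta)f}.$$

**Proof.** Suppose not. Put $\tilde{\mathbb P}=\mathbb P(\cdot\mid E)$ and $m=\lceil f\rceil$. Throughout, $f_0$ is taken large in terms of $\eta$ and $\gamma$.

Two independent $\tilde{\mathbb P}$-samples of $\sigma$ differ in at most $\eta k$ places with probability at most $e^{-\eta f}$. Let $S$ be the set formed by $m$ independent uniform points of $X$. On average over $S$, the two samples agree on $S$ with probability at most
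$$e^{-\eta f}+(1-\eta)^m\le2e^{-\eta f}.$$
By Lemma 7, the $\tilde{\mathbb P}$-expected number of bad sites in $S$ is on average at most $m(\gamma+e^{f-2k})\le2\gamma m$. By Markov's inequality we can fix $S$, with $|S|\le m$, such that
$$\sum_u\tilde{\mathbb P}(\sigma|_S=u)^2\le6e^{-\eta f},\qquad\tilde{\mathbb E}\,\#\{\text{bad sites in }S\}\le6\gamma m. \tag{9}$$

With $\tilde{\mathbb P}$-probability at least $1/2$, the set $S$ has at most $12\gamma m$ bad sites. The number of ways to specify these sites and their colours is at most
$$e^{(h(12\gamma)+12\gamma\log2)m}\le\tfrac12e^{\eta m/4}.$$
So one specification defines an event $F$ with $\tilde{\mathbb P}(F)\ge e^{-\eta m/4}$. Let $S'\subset S$ be the deterministic set of sites that are good on $F$.

Let $\mathcal P$ be the set of $u\in\{0,1\}^{S'}$ with
$$\tilde{\mathbb P}(F,\ \sigma|_{S'}=u)\ge2^{-m-1}\,\tilde{\mathbb P}(F).$$
These patterns carry at least half of $\tilde{\mathbb P}(F)$. By Cauchy–Schwarz and (9),
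$$|\mathcal P|\ge\tfrac1{24}e^{\eta f-\eta m/2}\ge e^{\eta m/3}>e^{h(\gamma)m}\ge\sum_{t\le\gamma m}\binom mt.$$
By the Sauer–Shelah lemma, there is $T\subset S'$ with $|T|>\gamma m\ge2$ such that every colouring of $T$ is the restriction of a pattern in $\mathcal P$.

By (P2), on $F$ no path of $G[W]$ joins the boxes $\Lambda_b(x)$ and $\Lambda_b(y)$ of two differently coloured sites of $T$. Define $E_B$ as in Lemma 6 with $W_x=\Lambda_b(x)$. Then for every $B\subset T$,
$$\mathbb P(E_B)\ge e^{-f}\,2^{-m-1}e^{-\eta m/4}>e^{-3m}\ge e^{-(3/\gamma)|T|}.$$
Lemma 6 gives $x\in T$ with $\mathbb P(E_{\{x\}})\ge2\varepsilon_1$. Hence $\mathbb P(x\not\equiv_Wy)\ge2\varepsilon_1$ for any other $y\in T$, a contradiction. ∎

## 5. A majority cluster

Let $Q$ be a cube of $L^d$ points of $\mathbb Z^d$, with a window $W$. A class of $\equiv_W$ is a *majority class* if it contains more than $(1-\zeta)|Q|$ points of $Q$.

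**Proposition 9.** *There is $L_*$, independent of $Q$ and $W$, such that the following holds for all multiples $L\ge L_*$ of $s$. If $\mathbb P(x\not\equiv_Wy)\le\varepsilon_1$ for all $x,y\in Q$, then*
$$\mathbb P(\text{there is no majority class})\le\xi^{-1}e^{-\sqrt L}.$$

**Proof.** Let $E$ be the event that there is no majority class, and suppose that $\mathbb P(E)>\xi^{-1}e^{-\sqrt L}$.

On $E$, choose a colouring $\sigma:Q\to\{0,1\}$, constant on classes, in which both colours have density at least $\zeta$. To obtain it, give colour $1$ to a class of density at least $\zeta$ if there is one. Otherwise add classes until their total density first reaches $\zeta$. Off $E$, put $\sigma=0$. Call an interval of an axis-parallel line *split* if its endpoints have different colours.

**Choice of intervals.** On $E$, two independent uniform points of $Q$ have different colours with probability at least $\zeta$. Pass from one to the other by changing one coordinate at a time. It follows that two independent uniform points on a uniformly chosen axis-parallel line of $Q$ have different colours with probability at least $\zeta/d=2\xi$.

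Choose uniformly a direction and a residue class modulo $s$ for the transverse coordinates. This selects $k=(L/s)^{d-1}$ parallel lines. On each line take the interval between two independent uniform points. On $E$, at least $\xi k$ of these intervals are split with probability at least $\xi$.

By Fubini's theorem we can therefore fix $k$ such lines, each with a *root* interval, so that the event $E_0$ that at least $\xi k$ roots are split has probability at least $e^{-\sqrt L}$. Any set containing one point from each line is separated.

**The search.** Let $n=\lceil\log_2L\rceil$. On each line we keep a deterministic stack of intervals, which initially contains only the root. We run $4n$ rounds.

In each round, apply Lemma 8 three times: to the left endpoints of the $k$ top intervals, to their right endpoints, and to their midpoints (rounded down). Each application provides deterministic guesses for $k$ colours. It also replaces the current event $E_t$ by the subevent $E_{t+1}$ on which at most $\eta k$ of these guesses are wrong. Then update each stack as follows.

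- If the two endpoint guesses agree, remove the top interval, unless it is the only interval in the stack.
- If they differ and the top interval has length at most $1$, push a copy of it.
- If they differ and the top interval is longer, push the half whose endpoints have different guesses.

We obtain $\mathbb P(E_t)\ge\exp(-(1+\eta)^t\sqrt L)$ for $t\le12n$. Lemma 8 applies each time, because $12\eta/\log2<1/4$ gives, for large $L$,
$$f_0\le\sqrt L\le(1+\eta)^{12n}\sqrt L\le L^{3/4}\le k.$$
The last inequality uses $d\ge2$. In particular,
$$\mathbb P(E_{12n})\ge e^{-k}. \tag{10}$$

**The outcome.** On $E_{12n}$ there are at most $12n\eta k$ wrong guesses in total. So at most $12\eta k=\xi k/2$ lines have more than $n$ wrong guesses. Hence at least $\xi k/2$ lines have a split root and at most $n$ wrong guesses.

On such a line, consider the number of split intervals in the stack minus the number of unsplit ones. A round with three correct guesses pushes a split interval or removes an unsplit one, so it raises this score by one. Any other round lowers the score by at most one. The final score is therefore at least $2n+1$.

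It follows that some split interval lies at least $n$ places above the root. Its length is at most $1$, so all intervals above it are copies of it. Thus the top interval consists of two neighbouring sites of different colours. By (P1), its left endpoint is bad.

The left endpoints of the final top intervals form a deterministic separated set of size $k$. On $E_{12n}$, at least $\xi k/2\ge\gamma k$ of them are bad. Lemma 7 gives $\mathbb P(E_{12n})\le e^{-2k}$, which contradicts (10). ∎

## 6. Proof of Theorem 4

### Induction on scales

Put $L_n=2^nL_0$ and $\delta_n=\xi^{-1}e^{-\sqrt{L_n}}$. Here $L_0\ge L_*$ is a multiple of $2s$, large enough that
$$(4d+2)\sum_{n\ge0}\delta_n\le\varepsilon_1/2.$$
By uniqueness, choose $R_0\ge b_2$ so that, with probability at least $1-\varepsilon$, all vertices of $\mathcal C_\infty$ in $\Lambda_{L_0+b}$ are connected within $\Lambda_{R_0}$. For $x\in\mathbb Z^d$, set
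$$Q_n(x)=x+\{0,\dots,L_n-1\}^d,\qquad W_n(x)=\Lambda_{R_0+2L_n}(x).$$
Let $M_n(x)$ be the event that $Q_n(x)$ has a majority class for the window $W_n(x)$. We claim that
$$\mathbb P(M_n(x))\ge1-\delta_n\qquad\text{for all }n\ge0. \tag{11}$$

For $n=0$, two points of $Q_0(x)$ are inequivalent with probability at most $3\varepsilon\le\varepsilon_1$, so Proposition 9 applies. Also, by Markov's inequality, $x$ itself belongs to a majority class of $Q_0(x)$, except with probability at most $2\varepsilon+\varepsilon/\zeta\le\varepsilon_1/4$.

Assume (11) up to $n$, and let $y,y'\in Q_{n+1}(x)$. Choose points $y=z_0,\dots,z_{4d}=y'$ in $Q_{n+1}(x)$ such that consecutive points differ in at most one coordinate, and by at most $L_n/2$. Consider the chain of cubes
$$Q_0(y),\dots,Q_n(y),\ Q_n(z_1),\dots,Q_n(z_{4d-1}),\ Q_n(y'),\dots,Q_0(y').$$
All their windows lie in $W_{n+1}(x)$. Consecutive cubes share at least a fraction $2^{-d}>2\zeta$ of the larger one, so their majority classes intersect whenever both exist. Therefore
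$$\mathbb P\big(y\not\equiv_{W_{n+1}(x)}y'\big)\le2\cdot\frac{\varepsilon_1}4+(4d+2)\sum_{t\le n}\delta_t\le\varepsilon_1.$$
Proposition 9 now gives (11) for $n+1$.

### Lowering the intensity

Take $n$ with $L_n\ge R_0$, and put $a=L_n/2$ and $R=12a$. Call $z\in\mathbb Z^d$ *occupied* if $M_n(az)$ occurs. In that case let $\mathcal C_z$ be the cluster of $G[W_n(az)]$ containing the representatives of the majority class.

Occupation depends only on $G[\Lambda_{6a}(az)]$, so the field of occupied sites is $12$-dependent. Also $\mathcal C_z\subset\Lambda_{6a}(az)$, so the edges of $\mathcal C_z$ have length at most $R$. If two neighbours $z,z'$ are occupied, then $\mathcal C_z$ and $\mathcal C_{z'}$ share a vertex.

By [LSS], there is $\delta_*=\delta_*(d)>0$ such that every $12$-dependent field with marginals at least $1-\delta_*$ dominates Bernoulli site percolation with parameter $1-10^{-4}$. Fix $n$ as above with $\delta_n<\delta_*$.

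The law of $G_\rho[\Lambda_{6a}]$ is continuous in $\rho$ in total variation. So, with the same definition of occupation, the domination also holds at some $\lambda'<\lambda$. By monotonicity it suffices to prove the theorem for $\rho=\lambda'$. Below, *open* and *closed* refer to the dominated Bernoulli process.

This process percolates in the plane $\mathbb Z^2\times\{0\}^{d-2}$, which gives the statement about slabs.

### Counting crossings

Let $\ell$ be large, put $N=\lfloor\ell/a\rfloor-6$, and consider
$$\mathcal D=\{(z_1,z_2)\in\mathbb Z^2:z_1\ge-2N,\ |z_2|\le N+(z_1-2N)_+\}.$$
Suppose that $\mathcal D$ does not contain $N$ disjoint infinite open paths starting on its left side. By compactness and Menger's theorem, closing fewer than $N$ sites then separates the left side from some column.

By planar duality, there is a self-avoiding $*$-path (diagonal steps allowed) across $\mathcal D$ from top to bottom with fewer than $N$ open sites. If it has $t$ sites, then $t>2N$ and it starts in $[-t,t]^2$. At least half of its sites are closed. The probability that such a path exists is thus at most
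$$\sum_{t>2N}(2t+1)^2\,8^t\,2^t\,10^{-2t}\le e^{-N}$$
for large $N$.

Apply this independently in the $(2N+1)^{d-2}$ planes with $|z_3|,\dots,|z_d|\le N$. At least half of the planes succeed, except with probability at most
$$(2e^{-N/2})^{(2N+1)^{d-2}}\le e^{-c\ell^{d-1}}.$$
We then have at least $N^{d-1}/2$ disjoint infinite open paths. All of them lie in the unique infinite open cluster of $\mathbb Z^d$, so the corresponding sets $\mathcal C_z$ lie in one infinite cluster of $G^R_{\lambda'}$.

Stop each path when it first reaches $z_1=2N$. The union of the sets $\mathcal C_z$ along it is connected and lies in $\mathbb R\times[-\ell,\ell]^{d-1}$. It has vertices to the left and to the right of $\Lambda_\ell$. Since $R<2\ell$, it contains a crossing.

Each vertex lies in at most $13^d$ of the sets $\mathcal C_z$. So any vertex set meeting all these crossings has size at least $13^{-d}N^{d-1}/2$. Menger's theorem gives that many vertex-disjoint crossings in the same infinite cluster. ∎

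## 7. Proofs of Theorem 1 and Corollary 2

Call $\varphi$ *irreducible* on a set $\mathbb Y$ of positive measure if $\mathbb Y$ cannot be split into two sets of positive measure between which $\varphi=0$ almost everywhere. We use two known results.

- [BJR, Lemma 5.17], applied with a probability measure equivalent to $\mu$: there are countably many disjoint sets $\mathbb X_i$ of positive measure such that $\varphi$ is irreducible on each and vanishes almost everywhere outside $\bigcup_i\mathbb X_i^2$.
- [CL, Theorem 12.1], as recalled in [FH, Section 2]: a stationary marked model with finite mean degree has at most one infinite cluster if $\sum_{n\ge1}\varphi^{(n)}>0$ almost everywhere. Here $\varphi^{(n)}$ is the $n$-th iterate of the integral kernel $\varphi$.

Irreducibility implies the last condition. Indeed, for almost every $s$ the set $\{t:\sum_n\varphi^{(n)}(s,t)>0\}$ has positive measure, and $\varphi$ vanishes almost everywhere between this set and its complement.

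**Proof of Theorem 1.** By stationarity and irreducibility, a translate of $\mathbb X_i$ is either equal to $\mathbb X_i$ or disjoint from it, up to null sets. Small translates meet $\mathbb X_i$ in positive measure, by continuity of translation in $L^1$. So $\mathbb X_i$ is invariant under all translations, and it equals some $\mathbb R^d\times\mathbb M_i$ up to a null set.

Apart from isolated vertices, $G_\lambda$ is therefore the disjoint union of the submodels with marks in $\mathbb M_i$. One of them percolates with positive probability, hence almost surely by ergodicity. It has intensity $\lambda\nu(\mathbb M_i)$ and mark law $\nu(\cdot\mid\mathbb M_i)$. It satisfies (B), and by [CL] it has exactly one infinite cluster. Apply Theorem 4 to this submodel. ∎

**Proof of Corollary 2.** Part (a) is immediate from Theorem 1.

For (b), let $\|J\|=\sum_mJ(m)$. Take marks $m\in\mathbb Z^d\setminus\{0\}$ with $\nu(m)=J(m)/\|J\|$, and intensity $\lambda=\beta\|J\|/2$. Let the point $(x,m)$ represent the edge $\{\lfloor x\rfloor,\lfloor x\rfloor+m\}$, and join two points when their edges share an endpoint. This model is $\mathbb Z^d$-invariant and has $\Delta\le4$.

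The edge $\{u,v\}$ is represented by a Poisson number of points with mean $\beta J(u-v)$, independently for different edges. So the infinite clusters correspond to those of long-range percolation. If the latter percolates at $\beta$, it almost surely has exactly one infinite cluster [GKN]. Theorem 4 then gives percolation at a smaller parameter, so $\beta\ne\beta_c$.

For the truncation statement, delete the points with $|m|>r$ instead of lowering the intensity in Section 6. As $r\to\infty$, the law of the resulting graph in $\Lambda_{6a}$ converges to that of $G_\lambda[\Lambda_{6a}]$ in total variation. So for large $r$ the occupied sites still percolate. ∎

## 8. Proof of Theorem 3

Take marks $j\in\{0,1,2,\dots\}$ with $\nu(j)=(1-2^{-d})2^{-dj}$. Join $(x,i)$ and $(y,j)$ exactly when
$$|x-y|\le2^{\max(i,j)}\quad\text{and}\quad|i-j|\le1+\sqrt{\min(i,j)}.$$
Constants below depend only on $d$. At intensity $1$, the expected degree of mark $i$ is at most $C(1+\sqrt i)\,2^{d\sqrt i}$, which has all moments under $\nu$. The model is irreducible, so it has at most one infinite cluster by [CL].

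**Percolation.** Start at the origin and examine the marks $j=0,1,\dots$ in turn. If there is a vertex of mark $j$ within distance $2^j$ of the current position, move to one. These trials are independent and have the same positive probability of success.

By Borel–Cantelli, for all large $i$ there is a success in $(i,i+\sqrt i\,]$. So all but finitely many moves follow edges, and $G_\rho$ percolates for every $\rho>0$.

**Absence of crossings.** We use a recursion in the manner of Gouéré [Go1]. With $r=2^n$, let $\pi_n$ be the probability that a path with marks at most $n$ joins $\Lambda_r$ to the complement of $\Lambda_{2r}$. This event depends only on the vertices in $\Lambda_{3r}$.

Except with probability $C\rho$, the box $\Lambda_{48r}$ contains no vertex with mark in $(n,n+4]$. In that case a path realising the event of $\pi_{n+4}$, stopped on leaving $\Lambda_{32r}$, has steps of length at most $r$. It therefore has vertices with norms in $[15r,16r]$ and in $[25r,26r]$. So two translates of the event of $\pi_n$ occur, centred at points of $r\mathbb Z^d\cap\Lambda_{27r}$ more than $6r$ apart. By independence,
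$$\pi_{n+4}\le C\pi_n^2+C\rho,\qquad\pi_0,\dots,\pi_3\le C\rho.$$
If $4C^2\rho\le1$, induction gives $\pi_n\le2C\rho$ for all $n$.

Given $\ell\ge4$, choose $r=2^n$ with $4r\le\ell<8r$. Consider the vertices in $\mathbb R\times[-\ell,\ell]^{d-1}$ that have a mark $j>n$ and lie within distance $2^j$ of $\Lambda_\ell$. Since $d\ge2$, their expected number is at most
$$C'\rho\sum_{j>n}2^{-dj}\,2^j\,\ell^{d-1}\le C''\rho.$$
If there are none, every crossing has all its marks at most $n$. It then realises one of a bounded number of translates of the event of $\pi_n$. So a crossing exists with probability $O(\rho)$, uniformly in $\ell\ge4$. ∎
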